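\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\UU}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\p}{\partial}
\newcommand{\DCF}{\operatorname{DCF}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\RU}{\operatorname{U}}

\title[D-torsors and the KdV equation]{Parameterized D-torsors and the geometric triviality of the Korteweg--de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

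\begin{document}

\begin{abstract}
Working in differential fields of characteristic zero with $m\geq 2$ commuting derivations, we determine when generic solutions of the Korteweg--de Vries equation and their derivatives are algebraically dependent. Over any differential ground field, this happens exactly when two of the solutions are joined by a chain of Darboux transformations. The proof rests on the Galois group of a parameterized D-torsor of dressing operators.

As a consequence, we show that $\DCF_{0,m}$ has geometrically trivial regular types of infinite Lascar rank; more precisely, it has one of rank $\omega^r$ if and only if $r<m$. We also deduce that a generic solution remains generic over every generalized strongly normal extension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In classical Picard--Vessiot theory, the algebraic relations among the solutions of a linear differential equation are governed by a group: they cut out a torsor for the Galois group. Many nonlinear ordinary equations behave in the opposite way, in that every dependence among solutions comes from a dependence between two of them. For instance, distinct solutions of the first Painlev\'e equation are independent \cite{Nishioka}, and dependences among solutions of the equation of the $j$-function come from modular polynomials \cite{FS}. This behaviour is called \emph{geometric triviality}.

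In model-theoretic terms, types in the theory $\DCF_{0,m}$ of differentially closed fields with $m$ commuting derivations decompose into \emph{regular} types. A regular type is either trivial, or nontrivial and locally modular, or not locally modular. When $m=1$, every regular type of infinite Lascar rank is nonorthogonal to the generic type of the field, so triviality only occurs in finite rank. The classification for $m\geq 2$ was begun by Moosa, Pillay and Scanlon, who reduced the third case to linear equations.

\begin{theorem}\cite{MPS}\label{thm:MPS}
A regular type of $\DCF_{0,m}$ which is not locally modular is nonorthogonal to the generic type of a definable subgroup of the additive group.
\end{theorem}

Suer \cite{Suer} then obtained locally modular regular types of infinite rank from the heat equation; these too are generic types of groups. On the nonlinear side, Kowalski recently proved the following (his paper also reports strongly minimal sets of infinite transcendence degree).

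\begin{theorem}\cite{Kowalski}
In $\DCF_{0,2}$, the generic type of the inviscid Burgers equation has Lascar rank $1$ and Morley rank $\omega$.
\end{theorem}

Thus the examples of infinite Lascar rank come from groups, while the nonlinear examples turn out to have Lascar rank one. This leaves a basic case of the classification undecided. \emph{Is there a trivial regular type of infinite Lascar rank in $\DCF_{0,m}$, or is every regular type of infinite rank nonorthogonal to the generic type of a group?} To our knowledge this has remained open. We answer it by showing that the Korteweg--de Vries (KdV) equation provides such a type, and we do so by finding all dependences among its generic solutions.

Let us give the details. Work in a saturated model $(\UU,\Pi)\models\DCF_{0,m}$, where $m\geq 2$ and $\Pi=\{\p_t,\p\}\cup\Gamma$. The $m-2$ derivations in $\Gamma$ act as parameters. We write $a_t=\p_t a$ and $a'=\p a$, and put $\Sigma=\{\p\}\cup\Gamma$. By a \emph{solution} we mean an element $u\in\UU$ with
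\begin{equation}\label{kdv}
u_t=u'''+6uu'.
\end{equation}
A solution is \emph{generic} over a differential field $K$ if its $\Sigma$-derivatives (including $u$ itself) are algebraically independent over $K$. For $m=2$ this just says that $u$ satisfies no algebraic ordinary differential equation in $\p$ over $K$. Set
$$L_u=\p^2+u,\qquad B_u=4\p^3+6u\p+3u'.$$
If $u$ is a solution, $\mu'=\mu_t=0$, and $y\neq0$ satisfies
\begin{equation}\label{lax}
L_uy=\mu y,\qquad y_t=B_uy,
\end{equation}
then $u+2(y'/y)'$ is again a solution, called a \emph{Darboux transform} of $u$. This is the B\"acklund transformation of Wahlquist and Estabrook \cite{WE}. We call $v$ \emph{Darboux equivalent} to $u$ if it is obtained from $u$ by finitely many (possibly zero) such steps.

It is natural to ask whether KdV has any other B\"acklund transformations, or any relations which involve three or more solutions in an essential way. The closest result that we know of is due to Igonin \cite{Igonin}. He computed the Lie algebras governing the coverings of \eqref{kdv}, and deduced that no B\"acklund transformation connects it with the linear equation $u_t=u'''$. We are not aware of an earlier classification of the relations between solutions of \eqref{kdv} itself. Our main theorem gives one.

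\begin{theorem}[{\bf Main result}]\label{thm:intro}
Let $m\geq2$ and let $K$ be a differential subfield of $\UU$.
\begin{enumerate}
\item Let $u_1,\dots,u_n$ be solutions of \eqref{kdv}, each generic over $K$. Their $\Sigma$-derivatives are algebraically dependent over $K$ if and only if $u_j$ is Darboux equivalent to $u_i$ for some $i\neq j$.
\item The generic type of \eqref{kdv} is regular, trivial, and of Lascar rank $\omega^{m-1}$. Moreover, $\DCF_{0,m}$ has a trivial regular type of Lascar rank $\omega^r$ if and only if $r<m$.
\item A solution which is generic over $K$ remains generic over $K\langle a\rangle$ whenever $a$ is a generic point over $K$ of a $K$-definable torsor. In particular, it remains generic over every generalized strongly normal extension of $K$.
\end{enumerate}
\end{theorem}

For $m=n=2$, part (1) says that every algebraic auto-B\"acklund transformation of KdV which fixes the independent variables is, at its generic point, a composite of the classical ones. There is no restriction on its order or its coefficients. Parts (2) and (3) show that the conclusion of Theorem~\ref{thm:MPS} does not extend to all regular types of infinite rank.

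Our terminology for torsors comes from the work of Le\'on S\'anchez and Meretzky \cite{LSM}, which builds on \cite{LS,LSP}. They split $\Pi$ into principal and parametric derivations and present differential Galois extensions, including infinite-dimensional ones, by $\#$-equations on \emph{parameterized D-torsors}. The class of the torsor in differential cohomology then serves as an obstruction. By part (3), the KdV equation is not itself of this form. However, the operators which conjugate its linearization to one with $\p$-constant coefficients give a tower of parameterized D-torsors. We show that a field generated by two dependent solutions is too small to split this tower. The resulting nontrivial Galois group forces the linearization of any relation to respect the Lenard recursion operator, and from this we recover the Darboux transformations.

Several other ingredients are borrowed. Forking is studied by linearization in \cite{MPS,DF}. The conserved densities, the recursion operator and the squared eigenfunctions are from \cite{MGK,GGKM}, and dressing operators are a standard tool, see \cite{Dickey}. The interplay between formal recursion operators and conserved densities is the basis of the symmetry approach to integrability \cite{MSS}.

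Sections~\ref{sec:prelim} and~\ref{sec:darboux} contain preliminaries and the linearization of a relation. The torsor is studied in Section~\ref{sec:torsor}. In Section~\ref{sec:schur} we pass from recursion operators back to the operators $L_u$, and Theorem~\ref{thm:intro} is proved in Section~\ref{sec:main}.

\section{Some model-theoretic preliminaries}\label{sec:prelim}

We keep the notation of the introduction. The letters $K,E,F$ denote small $\Pi$-subfields of $\UU$, and $K\langle a\rangle$ is the $\Pi$-field generated by $a$ over $K$. For $\Xi\subseteq\Pi$ we write $\Theta_\Xi$ for the set of monomials in $\Xi$, and $K^\p$ denotes the $\p$-constants of $K$. We put
$$\CC=\{a\in\UU: a'=0\},\qquad \CC_0=\{a\in\CC:a_t=0\}.$$
Lascar rank is denoted by $\RU$. Our reference for stability theory is \cite{Pillay}.

\begin{fact}\cite[\S II.12]{Kolchin}\label{fact:kolchin}
For a finite tuple $a$ there is a polynomial $\omega_{a/K}$ whose value at large $h$ is the transcendence degree over $K$ of the $\Pi$-derivatives of $a$ of order at most $h$. Its degree, the \emph{$\Pi$-type} of $K\langle a\rangle/K$, is at most $m$, with equality exactly when some entry of $a$ is $\Pi$-transcendental over $K$. If $b$ is a finite tuple from $K\langle a\rangle$, then $\omega_{b/K}(h)\leq\omega_{a/K}(h+h_0)$ for some $h_0$ and all large $h$.
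\end{fact}

\begin{fact}[see \cite{McGrail,Suer}]\label{fact:dcf} \
\begin{enumerate}
\item $\DCF_{0,m}$ is $\omega$-stable and eliminates quantifiers. Tuples are independent over $K$ exactly when the $\Pi$-fields they generate are algebraically independent over $K$.
\item If $K\langle a\rangle/K$ has $\Pi$-type at most $r$, then $\RU(a/K)<\omega^{r+1}$.
\item The field of constants of $m-r$ of the derivations, equipped with the other $r$, is a model of $\DCF_{0,r}$ (an algebraically closed field if $r=0$). It is stably embedded, has no further induced structure, and has Lascar rank $\omega^r$.
\end{enumerate}
\end{fact}

The general lower bound for Lascar rank announced in \cite{McGrail} is false \cite{Suer}, and we do not use it.

\begin{fact}\label{fact:galois} \
\begin{enumerate}
\item \cite[Appendix]{CH} As $\CC$ is stably embedded, an element of $\UU$ fixed by every automorphism in $\Aut_\Pi(\UU/F\cup\CC)$ lies in the compositum $F\CC$.
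\item \cite[\S2]{LSP}, \cite[Fact 2.2]{LSM} A generalized strongly normal extension of $K$ has the form $K\langle a\rangle$, where the realizations of $\operatorname{tp}(a/K)$ form a $K$-definable torsor for a $K$-definable group.
\end{enumerate}
\end{fact}

A stationary regular type $p$ is \emph{trivial} if, over any set $A$ containing its domain, pairwise independent realizations of $p|A$ are independent. The next lemma is well known.

\begin{lemma}\label{lem:groups}
A trivial regular type $p$ is orthogonal to every generic type of a definable torsor.
\end{lemma}

\begin{proof}
Work over a sufficiently saturated small model $M$ over which everything is defined. A generic type of the torsor is then interdefinable with the generic type $q$ of a connected group. Let $g_1,g_2$ be independent realizations of $q$ and $g_3=g_1g_2$. The $g_i$ are pairwise independent realizations of $q$. By superstability, $g_i$ is domination equivalent to a finite independent tuple $e_i$ of realizations of regular types, and the entries nonorthogonal to $p$ may be taken to realize $p|M$ (see \cite[Chapter 1, \S4]{Pillay}). The $e_i$ are pairwise independent, and $e_1e_2$ dominates $g_1g_2$.

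If $p$ is nonorthogonal to $q$, some entry $w$ of $e_3$ realizes $p|M$. It forks with $g_3$, hence with $g_1g_2$, hence with $e_1e_2$. So it forks with the tuple of those entries of $e_1e_2$ which realize $p|M$. By triviality it forks with a single such entry, contradicting the pairwise independence of the $e_i$.
\end{proof}

We will use the Kolchin--Ostrowski theorem \cite{Kolchin68} in the following form.

\begin{fact}\label{fact:KO}
Let $(a_i)$ be a family in $E$ which is $E^\p$-linearly independent modulo $\p E$, and let $\varphi_i\in\UU$ satisfy $\varphi_i'=a_i$. Then the $\varphi_i$ are algebraically independent over $E$, and the field they generate over $E$ has the same $\p$-constants as $E$.
\end{fact}

No hypothesis on constants is needed here. Indeed, the statement follows by induction from the familiar case of one primitive $\varphi$, in which every element of $E(\varphi)$ with derivative in $E$ lies in $E^\p\varphi+E$.

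Finally we describe the generic type of \eqref{kdv}. On the ring of $\Sigma$-polynomials in $y$ over $K$, there is a unique extension of $\p_t$ which commutes with $\Sigma$ and sends $y$ to $y'''+6yy'$. So generic solutions over $K$ exist, and they all have the same type over $K$. For any solution $u$ we have $K\langle u\rangle=K(\theta u:\theta\in\Theta_\Sigma)$. Hence the generic solutions over $K$ are the realizations of $p|K$ for one stationary type $p$ over $\QQ$. Several of them are independent over $K$ exactly when all their $\Sigma$-derivatives are algebraically independent over $K$. From now on $p$ denotes this type.

\begin{lemma}\label{lem:small}
If a solution $v$ is not generic over $E$, then $E\langle v\rangle/E$ has $\Pi$-type at most $m-2$.
\end{lemma}

\begin{proof}
By \eqref{kdv}, the $\Pi$-derivatives of $v$ of order at most $h$ are polynomials in its $\Sigma$-derivatives of order at most $3h$. Now apply Fact~\ref{fact:kolchin} to the $m-1$ derivations in $\Sigma$, noting that $v$ is $\Sigma$-algebraic over $E$.
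\end{proof}

\section{Darboux transformations and recursion operators}\label{sec:darboux}

Let $F((\p^{-1}))$ be the skew field of pseudo-differential operators $\sum_{i\leq n}a_i\p^i$ over $F$, see \cite[Chapter 1]{Dickey}. It contains the skew field of fractions $F(\p)$ of $F[\p]$, whose elements have the form $b^{-1}a$ with $a,b\in F[\p]$. We use the same notation over $\UU$. The derivation $S\mapsto S_t$ acts on coefficients. The following observation goes back to Schur.

\begin{lemma}\label{lem:schur}
If $g\in\CC((\p^{-1}))\setminus\CC$, then the centralizer of $g$ in $\UU((\p^{-1}))$ is $\CC((\p^{-1}))$.
\end{lemma}

\begin{proof}
The ring $\CC((\p^{-1}))$ is commutative. After subtracting an element of $\CC$, we may assume that $g$ has leading term $c\p^n$ with $n\neq0$. If $s\p^i$ is the highest term of an operator $S$ with $s'\neq0$, then $[g,S]$ has leading term $ncs'\p^{n+i-1}\neq 0$.
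\end{proof}

\begin{notation}
For $u\in\UU$ we put
\begin{align*}
Y_u&=\p^3+6u\p, & X_u&=\p Y_u\p^{-1}=\p^3+6u\p+6u',\\
H_u&=\p^3+4u\p+2u', & \Lambda_u&=\p^{-1}H_u=\p^2+4u+(\text{terms of negative order}).
\end{align*}
Thus $\p_t-X_u$ is the linearization of \eqref{kdv} at $u$, and $\Lambda_u$ is the Lenard operator, conjugated by $\p$.
\end{notation}

The following identities are classical and can be checked by direct computation.

\begin{fact}[see \cite{GGKM,Dickey,MS}]\label{fact:kdv}
Let $u$ be a solution.
\begin{enumerate}
\item $(L_u)_t=[B_u,L_u]$, and $B_u-4L_u^{3/2}$ has negative order. Here $L_u^{1/2}$ is the unique monic square root of $L_u$.
\item $(H_u)_t=X_uH_u-H_uY_u$; equivalently, $(\Lambda_u)_t=[Y_u,\Lambda_u]$.
\item For every $\mu\in\CC_0$ the system \eqref{lax} has a solution $y\neq0$ in $\UU$. For any such $y$, put $w=y'/y$. Then $\tilde u=u+2w'$ is a solution of \eqref{kdv}, and
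\begin{equation}\label{factor}
L_u-\mu=(\p+w)(\p-w),\qquad L_{\tilde u}-\mu=(\p-w)(\p+w).
\end{equation}
\end{enumerate}
\end{fact}

We call $S\in\UU((\p^{-1}))$ a \emph{recursion operator} for $u$ if $S_t=[Y_u,S]$. So $\Lambda_u$ is one. The next lemma is also essentially classical (compare \cite{MS}); we prove it in the form that we need.

\begin{lemma}\label{lem:darboux}
Let $u,v$ be solutions. Then $v$ is Darboux equivalent to $u$ if and only if $L_vW=WL_u$ for some nonzero $W\in\UU[\p]$. In this case, if $u$ is generic over $K$, then so is $v$, and the two are dependent over $K$.
\end{lemma}

\begin{proof}
By \eqref{factor} we have $L_{\tilde u}(\p-w)=(\p-w)L_u$, so a chain of Darboux transformations yields an operator $W$. Also $u=\mu-w'-w^2$ and $\tilde u=\mu+w'-w^2$ with $\mu'=0$. Hence each of $u,\tilde u$ is $\p$-algebraic over the $\p$-field generated by the other, which gives the last assertion.

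Conversely, take $W\neq0$ of least order $n$ with $L_vW=WL_u$. We use induction on $n$. The leading coefficient of $W$ lies in $\CC$, so we may assume that $W$ is monic. If $n=0$, then $u=v$. Suppose $n>0$ and put $W_1=W_t-B_vW+WB_u$. Applying $\p_t$ to $L_vW=WL_u$ and using Fact~\ref{fact:kdv}(1), we get $L_vW_1=W_1L_u$. By uniqueness of monic square roots $L_v^{3/2}W=WL_u^{3/2}$, so $B_vW-WB_u$ has order less than $n$. So does $W_t$, and therefore $W_1=0$.

It follows that the kernel of $W$ in $\UU$, an $n$-dimensional $\CC$-vector space, is stable under the commuting operators $\p_t-B_u$ and $L_u$. As $\CC$ is differentially closed, its elements killed by $\p_t-B_u$ form an $n$-dimensional vector space over the algebraically closed field $\CC_0$. Let $y$ be an eigenvector of $L_u$ in this space. It satisfies \eqref{lax}, and so defines a Darboux transform $\tilde u$ of $u$. Since $Wy=0$, we can write $W=W_2(\p-y'/y)$. Then $L_vW_2=W_2L_{\tilde u}$, and induction applies to $\tilde u$ and $v$.
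\end{proof}

We now linearize an arbitrary dependence between two solutions.

\begin{lemma}\label{lem:linearize}
Let $u,v$ be solutions, each generic over $K$, which are dependent over $K$. Put $F=K\langle u,v\rangle$. Then there is a nonzero $R\in F(\p)$ with
\begin{equation}\label{intertwine}
R_t=Y_vR-RY_u.
\end{equation}
\end{lemma}

\begin{proof}
The space $\Omega$ of K\"ahler differentials of $F/K$ is a left module over the ring of differential operators $F[\Pi]$, with $\delta(df)=d(\delta f)$ for $\delta\in\Pi$, see \cite{Johnson}. From \eqref{kdv} we get $\p_t\,du=X_u\,du$ and $\p_t\,dv=X_v\,dv$. Recall that elements of $F$ are algebraically independent over $K$ exactly when their differentials are $F$-linearly independent. So no nonzero element of $F[\Sigma]$ kills $du$ or $dv$, and there are $a,b\in F[\Sigma]$, both nonzero, with $a\,du=b\,dv$. Applying $\p_t$ gives
$$(a_t+aX_u)\,du=(b_t+bX_v)\,dv.$$
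Let $F(\Sigma)$ be the skew field of fractions of the Ore domain $F[\Sigma]$, and put $T=b^{-1}a$. In $F(\Sigma)\otimes_{F[\Sigma]}\Omega$ we have $du\neq0$ and $dv=T\,du$. Hence $a_t+aX_u=(b_t+bX_v)T$. Substituting $a=bT$, we obtain
\begin{equation}\label{Teq}
T_t=X_vT-TX_u.
\end{equation}

Write $\Gamma=\{\delta_1,\dots,\delta_{m-2}\}$ and embed $F(\Sigma)$ in the iterated skew field of pseudo-differential operators $F(\p)((\delta_1^{-1}))\cdots((\delta_{m-2}^{-1}))$. The operators $X_u$ and $X_v$ have order zero in each $\delta_i$. So the leading coefficient of $T$ with respect to $\delta_{m-2}$ again satisfies \eqref{Teq}. After $m-2$ such steps we reach a nonzero solution $T_0\in F(\p)$ of \eqref{Teq}, and we take $R=\p^{-1}T_0\p$.
\end{proof}

\section{The dressing D-torsor and its Galois group}\label{sec:torsor}

Let $z$ be an indeterminate with $z'=0$, and put $\lambda=z^2$. For $u\in\UU$, the Riccati equation
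\begin{equation}\label{riccati}
\chi'+\chi^2+u=\lambda
\end{equation}
has a solution $\chi=\chi_u=z+\sum_{i\geq1}\rho_iz^{-i}$ in $\UU((z^{-1}))$, whose coefficients are given by
$$2\rho_1=-u,\qquad 2\rho_{i+1}=-\rho_i'-\sum_{j+l=i}\rho_j\rho_l.$$
These are the conserved densities of KdV. We need two of their properties.
\begin{itemize}
\item[(a)] $\rho_i-(-\frac12)^iu^{(i-1)}$ is a polynomial over $\QQ$ in the $u^{(j)}$ with $j<i-1$.
\item[(b)] As a differential polynomial in $u$, the density $\rho_{2n-1}$ has degree $n$, and its part of degree $n$ is $c_nu^n$ with $c_n=(-1)^n\binom{1/2}{n}\neq0$.
\end{itemize}
Property (a) is immediate by induction. For (b), give $u^{(j)}$ weight $j+2$. Then $\rho_{2n-1}$ is homogeneous of weight $2n$, so its only possible monomial of degree at least $n$ is $u^n$. To find the coefficient take $u'=0$, in which case $\chi=\sqrt{z^2-u}$.

Consider the partition of $\Pi$ into $\DD=\{\p\}$ and $\Delta=\{\p_t\}\cup\Gamma$. In the terminology of \cite[\S3]{LSM}, the variety $V_n=\mathbb A^n$ with the section $s(\varphi)=(\varphi,\rho_1,\dots,\rho_n)$ is a parameterized $\DD/\Delta$-torsor for the group $\mathbb G_a^n$ with its zero section. Its $\#$-differential equation is
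\begin{equation}\label{sharp}
\varphi_i'=\rho_i\qquad(1\leq i\leq n),
\end{equation}
and the solution set $V_n^\#$ is a torsor for the infinite-dimensional group $\CC^n$. For $F\ni u$, its class in $\operatorname{H}^1_\Pi(F,\CC^n)$ is trivial exactly when \eqref{sharp} has a solution in $F$.

\begin{definition}
The \emph{dressing torsor} of $u$ is $V^\#=\varprojlim V_n^\#$. For $F\ni u$, its \emph{Galois group} $\Gal(V^\#/F)$ is the group of permutations of $V^\#$ induced by $\Aut_\Pi(\UU/F\cup\CC)$.
\end{definition}

\begin{theorem}\label{thm:nonsplit}
Let $u$ be a solution generic over $K$, and let $F$ be a finitely generated extension of $E=K\langle u\rangle$ of $\Pi$-type at most $m-2$. Then some $V_n^\#$ has no $F$-point, and $\Gal(V^\#/F)$ is nontrivial.
\end{theorem}

\begin{proof}
We begin with a statement over $E$.

\medskip
\noindent{\bf Claim.} The elements $\theta\rho_{2n-1}$, for $n\geq1$ and $\theta\in\Theta_\Gamma$, are $E^\p$-linearly independent modulo $\p E$.

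\begin{proof}[Proof of Claim]
The field $E$ is the fraction field of the polynomial ring $A=K[\theta u:\theta\in\Theta_\Sigma]$. Let $f\in A\setminus K$, and let $\theta u$ be a variable of $f$ of largest order in $\p$. Then the variable $\p\theta u$ occurs in $f'$ but not in $f$. Its coefficient in $f'$ is the partial derivative of $f$ with respect to $\theta u$, which is nonzero and of smaller degree than $f$. In particular $f$ does not divide $f'$. If $g\in E$ and $g'\in A$, then the denominator of $g$ in lowest terms divides its own derivative, and so $g\in A$. It also follows that $E^\p=K^\p$.

Suppose now that $\sum_{n\leq N}\ell_n(\rho_{2n-1})=g'$, where $g\in E$, $\ell_n\in K^\p[\Gamma]$ and $\ell_N\neq0$. Then $g\in A$. The derivations in $\Sigma$ preserve the grading of $A$ by degree, so by (b)
$$c_N\,\ell_N(u^N)=g_N',$$
where $g_N$ is the part of $g$ of degree $N$. The left side is nonzero, as $u^N$ is $\Gamma$-transcendental over $K$. Hence $g_N\notin K$, and the right side involves a variable $\p\theta u$. But the left side only involves variables $\theta u$ with $\theta\in\Theta_\Gamma$, a contradiction.
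\end{proof}

Write $F=E\langle a\rangle$, and suppose that every $\rho_i$ has a primitive $\varphi_i$ in $F$. By the Claim and Fact~\ref{fact:KO}, the $\theta\varphi_{2n-1}$, for $n\geq 1$ and $\theta\in\Theta_\Gamma$, are algebraically independent over $E$. Apply Fact~\ref{fact:kolchin} to $b=(\varphi_1,\varphi_3,\dots,\varphi_{2N-1})$. For each $N$ we get an $h_0$ such that
$$N\binom{h+m-2}{m-2}\leq\omega_{b/E}(h)\leq\omega_{a/E}(h+h_0)\quad\text{for all large }h.$$
As $\omega_{a/E}$ has degree at most $m-2$, comparing the coefficients of $h^{m-2}$ gives a contradiction for large $N$. So some $\rho_i$ is not in $\p F$.

Take such an $i$, and a point $(\varphi_j)_j\in V^\#$. By Fact~\ref{fact:KO}, the $\p$-field $F(\varphi_i)$ has constants $F^\p$, so it is linearly disjoint from $\CC$ over $F^\p$. It is therefore linearly disjoint from $F\CC$ over $F$, and so $\varphi_i\notin F\CC$. By Fact~\ref{fact:galois}(1), some element of $\Gal(V^\#/F)$ moves $\varphi_i$.
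\end{proof}

Next we recall how a point of $V^\#$ gives a dressing operator. Adjoin to the $\p$-field $\UU((z^{-1}))$ a transcendental element $e$ with $e'=ze$, and put $\MM_j=\UU((z^{-1}))e^j$ for $j=1,2$. The action of $\UU[\p]$ on $\MM_j$ extends to an action of $\UU((\p^{-1}))$. This action commutes with multiplication by $\CC((z^{-1}))$, and
$$\Big(\sum a_i\p^i\Big)e^j=\Big(\sum a_i(jz)^i\Big)e^j.$$
So $\MM_j$ is one-dimensional over the skew field $\UU((\p^{-1}))$. In particular, \emph{two operators which agree on a nonzero element of $\MM_j$ are equal}.

Fix $(\varphi_i)\in V^\#$ and put
$$\psi=\psi_u=\exp\Big(\sum_{i\geq1}\varphi_iz^{-i}\Big)e\in\MM_1.$$
Then $\psi'=\chi\psi$, so $\psi''=(\lambda-u)\psi$, which in turn gives $H_u(\psi^2)=4\lambda(\psi^2)'$. Thus
\begin{equation}\label{eigen}
L_u\psi=\lambda\psi,\qquad\Lambda_u(\psi^2)=4\lambda\psi^2.
\end{equation}
The \emph{dressing operator} is the monic operator $\Phi$ of order zero with $\Phi e^2=\psi^2$. Evaluating at $e^2$ and using \eqref{eigen}, we see that
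\begin{equation}\label{dress}
\Phi^{-1}\Lambda_u\Phi=\p^2.
\end{equation}

\begin{lemma}\label{lem:eigen}
The $\lambda$-eigenspace of $L_u$ in $\MM_1$ is $\CC((z^{-1}))\psi$, and the $4\lambda$-eigenspace of $\Lambda_u$ in $\MM_2$ is $\CC((z^{-1}))\psi^2$.
\end{lemma}

\begin{proof}
The equation $\p^2(fe^j)=j^2\lambda fe^j$ reads $f''+2jzf'=0$, and comparing degrees in $z$ gives $f'=0$. The second statement now follows from \eqref{dress}. The first follows in the same way, using the operator which sends $e$ to $\psi$.
\end{proof}

We can now make use of the Galois group.

\begin{proposition}\label{prop:commute}
Let $u\in F$ be a solution. Suppose that $\Gal(V^\#/F)$ is nontrivial and that $F$ contains an element $x$ with $x'=1$. Then every recursion operator $S\in F((\p^{-1}))$ for $u$ commutes with $\Lambda_u$.
\end{proposition}

\begin{proof}
Put $\tilde S=\Phi^{-1}S\Phi$ and $\tilde Y=\Phi^{-1}Y_u\Phi-\Phi^{-1}\Phi_t$. Then $\tilde Y$ is monic of order $3$, and
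\begin{equation}\label{dressed}
\tilde S_t=[\tilde Y,\tilde S].
\end{equation}
The same identity holds with $\Lambda_u$ in place of $S$. By \eqref{dress} this says that $[\tilde Y,\p^2]=0$, so $\tilde Y\in\CC((\p^{-1}))$ by Lemma~\ref{lem:schur}.

We claim that all coefficients of $\tilde S=\sum s_i\p^i$ lie in $\CC[x]$. This ring consists of the elements of $\UU$ killed by a power of $\p$. So it is stable under $\p$ and $\p_t$, and it contains $a$ whenever it contains $a'$. Suppose that $s_j\in\CC[x]$ for all $j>i$, and put $S_-=\sum_{j\leq i}s_j\p^j$. By \eqref{dressed}, the operator $[\tilde Y,S_-]-(S_-)_t$ has coefficients in $\CC[x]$. Its coefficient of $\p^{i+2}$ is $3s_i'$, so $s_i\in\CC[x]$. The claim follows by descending induction.

Choose $\sigma\in\Aut_\Pi(\UU/F\cup\CC)$ acting nontrivially on $V^\#$. Then $\sigma(\varphi_i)=\varphi_i+b_i$ with the $b_i\in\CC$ not all zero. Letting $\sigma$ act on coefficients, we get
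$$\sigma(\Phi)=\Phi g,\qquad g=\exp\Big(2\sum_{i\geq1}b_i\,2^i\p^{-i}\Big)\in\CC((\p^{-1}))\setminus\CC.$$
Now $\sigma$ fixes $S$, and by the claim it fixes $\tilde S$. Applying $\sigma$ to $\tilde S=\Phi^{-1}S\Phi$ therefore gives $\tilde S=g^{-1}\tilde Sg$. By Lemma~\ref{lem:schur}, $\tilde S\in\CC((\p^{-1}))$. So $\tilde S$ commutes with $\p^2$, and $S$ commutes with $\Lambda_u$.
\end{proof}

\begin{remark}
The hypothesis on the Galois group cannot be dropped. For $u=0$ and $F=\QQ(x,t)$ the torsor is split, and $x+3t\p^2$ is a recursion operator which does not commute with $\Lambda_0=\p^2$.
\end{remark}

\section{A rational version of Schur's lemma}\label{sec:schur}

In this section only the derivation $\p$ plays a role. We assume that $u$ and $v$ are each $\p$-transcendental over $\QQ$, and we put $k=\UU(\lambda)$, a $\p$-field with constants $\CC(\lambda)$. The first lemma is in the spirit of Drach \cite{Drach}.

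\begin{lemma}\label{lem:riccati}
The series $\chi=\chi_u$ is transcendental over $k$. If $f\in k(\chi)$ is nonzero and $f'/f\in k[\chi]$, then $f\in k$.
\end{lemma}

\begin{proof}
Let $\bar k$ be the algebraic closure of $k$ in the field of Puiseux series in $z^{-1}$ over $\UU$. We first show that \eqref{riccati} has no solution in $\bar k$. As $\p$ does not raise the degree in $z$, a Puiseux solution has leading term $\pm z$. Two solutions satisfy $(y_1-y_2)'=-(y_1+y_2)(y_1-y_2)$, so they are equal if they have the same leading term. Thus the only solutions are $\chi(z)$ and $\chi(-z)$.

If one of these were in $\bar k$, it would be algebraic over $k_0(z)$ for an algebraically closed subfield $k_0\subset\UU$ of finite transcendence degree. The Puiseux series over $k_0$ form an algebraically closed field, so all the $\rho_i$ would lie in $k_0$. But by (a) they are algebraically independent over $\QQ$.

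In particular $\chi$ is transcendental over $k$. Write $f=c\prod(\chi-a_i)^{n_i}$ with $c\in k$, distinct $a_i\in\bar k$, and nonzero integers $n_i$. As a rational function of $\chi$, the element $f'/f$ has residue $n_i(\lambda-u-a_i^2-a_i')\neq0$ at $a_i$. So if $f'/f\in k[\chi]$, the product is empty.
\end{proof}

\begin{proposition}\label{prop:centralizer}
The centralizers of $L_u$ and $\Lambda_u$ in $\UU(\p)$ are the rational function fields $\CC(L_u)$ and $\CC(\Lambda_u)$, respectively.
\end{proposition}

\begin{proof}
Suppose that $S=b^{-1}a$ commutes with $\Lambda_u$, where $a,b\in\UU[\p]$. By Lemma~\ref{lem:eigen}, $S(\psi^2)=f\psi^2$ with $f\in\CC((z^{-1}))$. So $a(\psi^2)=f\,b(\psi^2)$. Both $a(\psi^2)$ and $b(\psi^2)\neq0$ lie in $k[\chi]\psi^2$, and hence $f\in k(\chi)$. As $f'=0$, Lemma~\ref{lem:riccati} gives $f\in k$, and so $f=f_0(4\lambda)$ for a rational function $f_0$ over $\CC$. The operators $S$ and $f_0(\Lambda_u)$ agree on $\psi^2$, so they are equal. For $L_u$, use $\psi$ in place of $\psi^2$.
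\end{proof}

Let $N_u$ be the $k$-span of $\psi^2$, $\chi\psi^2$ and $\chi^2\psi^2$ in $\MM_2$. It has dimension $3$ by Lemma~\ref{lem:riccati}. It is stable under $\p$, which acts on coordinates by
\begin{equation}\label{sym2}
(a_0,a_1,a_2)\mapsto\big(a_0'+(\lambda-u)a_1,\ a_1'+2a_0+2(\lambda-u)a_2,\ a_2'+a_1\big).
\end{equation}

\begin{lemma}\label{lem:simple}
The only $\p$-stable $k$-subspaces of $N_u$ are $0$ and $N_u$.
\end{lemma}

\begin{proof}
If $f\psi^2$ spans a stable line, then $f'/f+2\chi\in k$. By Lemma~\ref{lem:riccati} we get $f\in k$ and then $\chi\in k$, which is false. Next, by \eqref{sym2}, the nondegenerate bilinear form attached to $a_1^2-4a_0a_2$ satisfies $\langle\alpha,\beta\rangle'=\langle\alpha',\beta\rangle+\langle\alpha,\beta'\rangle$. So the orthogonal of a stable plane would be a stable line.
\end{proof}

\begin{theorem}\label{thm:descent}
If $\Lambda_vR=R\Lambda_u$ for some nonzero $R\in\UU(\p)$, then $L_vW=WL_u$ for some nonzero $W\in\UU[\p]$.
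\end{theorem}

\begin{proof}
By Lemma~\ref{lem:eigen}, $R(\psi_u^2)=c\,\psi_v^2$ for a nonzero $c\in\CC((z^{-1}))$. Write $R=b^{-1}a$ with $a,b\in\UU[\p]$. Then $a(\psi_u^2)=c\,b(\psi_v^2)$ is a nonzero element of $N_u\cap cN_v$. By Lemma~\ref{lem:simple}, $N_u=cN_v$. Taking the fields generated over $k$ by ratios of elements of these spaces, we obtain $k(\chi_u)=k(\chi_v)$. Hence
$$\chi_v=\frac{g_{21}+g_{22}\chi_u}{g_{11}+g_{12}\chi_u}$$
for a matrix $G=(g_{ij})\in\operatorname{GL}_2(k)$. We may assume that the entries of $G$ lie in $\UU[\lambda]$ and have no common factor. Put
$$\Psi_u=\begin{pmatrix}\psi_u\\ \psi_u'\end{pmatrix},\qquad A_u=\begin{pmatrix}0&1\\ \lambda-u&0\end{pmatrix},$$
so that $\Psi_u'=A_u\Psi_u$, and similarly for $v$. Then $G\Psi_u=h\Psi_v$ for a nonzero $h\in\UU((z^{-1}))$. Differentiating gives
$$(G'+GA_u-A_vG)\Psi_u=\frac{h'}{h}\,G\Psi_u.$$
So $G^{-1}(G'+GA_u-A_vG)$ is a matrix over $k$ having the column $(1,\chi_u)$ as an eigenvector. As $\chi_u$ is transcendental over $k$, this matrix is scalar. Therefore $h'/h\in k$ and
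$$\frac{h'}{h}\,G=G'+GA_u-A_vG.$$
The right side has entries in $\UU[\lambda]$, and the entries of $G$ are coprime, so $h'/h\in\UU[\lambda]$. On the other hand, $h'/h=h_0'/h_0+O(z^{-1})$, where $h_0\in\UU$ is the leading coefficient of $h$. Hence $h'/h=h_0'/h_0$. After dividing $G$ and $h$ by $h_0$, we may assume that $h'=0$.

Write $g_{11}=\sum a_i\lambda^i$ and $g_{12}=\sum b_i\lambda^i$, and put $W=\sum(a_i+b_i\p)L_u^i$. Then $W\psi_u=g_{11}\psi_u+g_{12}\psi_u'=h\psi_v\neq0$. Both $L_vW$ and $WL_u$ send $\psi_u$ to $\lambda h\psi_v$, so they are equal.
\end{proof}

\section{The main result}\label{sec:main}

We return to the full set of derivations. Recall that $p$ denotes the generic type of \eqref{kdv}. We restate Theorem~\ref{thm:intro} in terms of $p$ and prove it.

\begin{theorem}\label{thm:main}
Let $m\geq2$ and let $K$ be a small differential subfield of $\UU$.
\begin{enumerate}
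\item Realizations $u_1,\dots,u_n$ of $p|K$ are dependent over $K$ if and only if $u_j$ is Darboux equivalent to $u_i$ for some $i\neq j$.
\item The type $p$ is regular and trivial, and $\RU(p)=\omega^{m-1}$. Moreover, $\DCF_{0,m}$ has a trivial regular type of Lascar rank $\omega^r$ if and only if $r<m$.
\item A realization of $p|K$ is independent over $K$ from every generic point of a $K$-definable torsor, and in particular from every generalized strongly normal extension of $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Darboux equivalent realizations are dependent by Lemma~\ref{lem:darboux}. For the converse, pass to a minimal dependent subfamily and adjoin all but two of its members to $K$. This leaves two solutions $u,v$, each generic over $K$, which are dependent over $K$. Darboux equivalence does not refer to $K$, so it suffices to treat this case. After adjoining an element independent from $(u,v)$ over $K$, we may also assume that $K$ contains an $x$ with $x'=1$.

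Put $F=K\langle u,v\rangle$. By Lemma~\ref{lem:small}, $F$ has $\Pi$-type at most $m-2$ over $K\langle u\rangle$. So, by Theorem~\ref{thm:nonsplit}, the dressing torsor of $u$ has nontrivial Galois group over $F$. Let $R\in F(\p)$ be given by Lemma~\ref{lem:linearize}, and put
$$S=R^{-1}\Lambda_vR\in F(\p).$$
By \eqref{intertwine} and Fact~\ref{fact:kdv}(2), $S$ is a recursion operator for $u$. Proposition~\ref{prop:commute} shows that $S$ commutes with $\Lambda_u$; equivalently, $R\Lambda_uR^{-1}$ commutes with $\Lambda_v$. Applying Proposition~\ref{prop:centralizer} to $u$ and to $v$, we get $\CC(S)=\CC(\Lambda_u)$. So $S$ is a fractional linear function of $\Lambda_u$ over $\CC$. Both operators are monic of order $2$, and hence $S=\Lambda_u+c$ with $c\in\CC$. In other words,
\begin{equation}\label{shift}
\Lambda_vR-R\Lambda_u=cR.
\end{equation}

Write $R=r_0\p^d+r_1\p^{d-1}+\cdots$ with $r_0\neq0$. The coefficients of $\p^{d+1}$ and $\p^d$ in \eqref{shift} give
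$$r_0'=0,\qquad 2r_1'+4(v-u)r_0=cr_0.$$
The coefficient of $\p^{d+1}$ in \eqref{intertwine} then gives
$$3r_1'+6(v-u)r_0=0.$$
Therefore $c=0$. By Theorem~\ref{thm:descent} and Lemma~\ref{lem:darboux}, $v$ is Darboux equivalent to $u$.

\medskip

(2) By Lemma~\ref{lem:small} and Fact~\ref{fact:dcf}(2), every forking extension of $p$ has rank less than $\omega^{m-1}$. So $\RU(p)\leq\omega^{m-1}$.

For the reverse inequality, let $u\models p$ and let $\mu_1,\dots,\mu_n$ be independent generic elements of $\CC_0$ over $\QQ\langle u\rangle$. Apply successive Darboux transformations to $u$ with eigenvalues $\mu_1,\dots,\mu_n$, and call the result $v$. By Lemma~\ref{lem:darboux}, $v\models p$. Let $W=(\p-w_n)\cdots(\p-w_1)$ be the product of the corresponding factors. Denote by $*$ the formal adjoint, that is, the anti-automorphism of $\UU(\p)$ which fixes $\UU$ and sends $\p$ to $-\p$. From \eqref{factor} we get
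$$L_vW=WL_u,\qquad W^*W=(-1)^n\prod_{i=1}^n(L_u-\mu_i).$$
Let $\sigma$ be an automorphism of $\UU$ fixing $u$ and $v$. Then $W^{-1}\sigma(W)$ commutes with $L_u$. By Proposition~\ref{prop:centralizer}, $\sigma(W)=Wf(L_u)$ for a rational function $f$ over $\CC$. As $L_u^*=L_u$, it follows that
$$\prod_{i=1}^n\big(\xi-\sigma(\mu_i)\big)=f(\xi)^2\prod_{i=1}^n(\xi-\mu_i)$$
in the rational function field $\CC(\xi)$. Both products have simple roots, so $\sigma$ permutes the $\mu_i$. Thus the $\mu_i$ are algebraic over $\QQ\langle u,v\rangle$, and by Fact~\ref{fact:dcf}(3)
$$\RU(p)\geq\RU(v/u)\geq\RU(\mu_1,\dots,\mu_n/u)=\omega^{m-2}\cdot n.$$
As $n$ is arbitrary, $\RU(p)=\omega^{m-1}$. A stationary type whose Lascar rank is a power of $\omega$ is regular, and $p$ is trivial by (1).

We turn to the ``moreover'' clause. For $1\leq r<m$, apply what we have just proved inside the constants of $m-r-1$ of the derivations in $\Gamma$, using Fact~\ref{fact:dcf}(3). For $r=0$, take the generic type of $y'=y^3-y^2$ in the constants of $\Pi\setminus\{\p\}$; it is minimal and trivial \cite{Rosenlicht}. Finally, by Facts~\ref{fact:kolchin} and~\ref{fact:dcf}(2), a type of rank at least $\omega^m$ has a $\Pi$-transcendental coordinate. It is then nonorthogonal to the generic type of $(\UU,+)$, so by Lemma~\ref{lem:groups} it is not a trivial regular type.

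\medskip

(3) The first assertion follows from (2) and Lemma~\ref{lem:groups}. The second follows from the first and Fact~\ref{fact:galois}(2).
\end{proof}

\begin{remark}
If $v$ is Darboux equivalent to $u$, the monic operator $W$ of least order with $L_vW=WL_u$ is unique. Its coefficients therefore lie in $\QQ\langle u,v\rangle$, and the criterion in (1) can be stated without reference to $\UU$. For example, let $u_1,\dots,u_n$ be meromorphic solutions of KdV on a domain in $\mathbb C^2$, none of which satisfies an algebraic ordinary differential equation in $x$ over $\mathbb C(x,t)$. Then the functions $\p_x^lu_i$ are algebraically dependent over $\mathbb C(x,t)$ if and only if, for some $i\neq j$, a nonzero differential operator in $\p_x$ with meromorphic coefficients intertwines $\p_x^2+u_i$ and $\p_x^2+u_j$.
\end{remark}

\end{document}
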